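# The exact asymptotics of best subset selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of best subset selection with Gaussian design when the sample size, the dimension and the sparsity are proportional. The residual sum of squares converges to the minimum of an explicit Parisi-type function of three variables. The estimation error and the numbers of false and true discoveries concentrate on the minimizers of this function. We deduce that a positive fraction of the discoveries is false at every point of the early path, even without noise. We also show that the replica-symmetric prediction is strictly wrong there. These results follow from a formula for regression with any smooth convex loss and an arbitrary, possibly nonconvex or discontinuous, separable penalty.

## 1. Introduction

Best subset selection (BSS) minimizes $|y-Xb|^2$ over vectors with at most $s$ nonzero entries. It is the estimator that the Lasso, SCAD and MCP were designed to imitate. Zhu and Wu [1] gave conditions under which BSS makes no false discovery on its *early path*, where $s$ is below the true sparsity $s^*$. Their sufficient condition requires $s^*\lesssim\log p$. They asked what happens under linear sparsity, $s^*\asymp p$, and in generalized linear models.

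**Previous results.**

* *Convex estimators* have exact asymptotics in this regime [2, 3]. In particular, false discoveries occur early on the Lasso path [4]. For the $\ell_0$ penalty, [4] shows asymptotically perfect selection when the signal strength tends to infinity.
* *Nonconvex estimators* satisfy Gordon's one-sided bound [5]. Exact results are known in regimes without replica symmetry breaking [6, 7]. For the $\ell_0$ penalty there are nonrigorous replica calculations, which indicate that replica symmetry does break [8, 9, 10]. See also the conjectures in [11].
* *Perceptron models* have recently been solved for Ising and spherical weights [12, 13, 14]. Chen and Mourrat [15] explain these formulas by a convexity property of those two weight distributions, which fails already for biased $\pm1$ weights. Camilli, Contucci, Gerace and Mingione [16] prove one-sided bounds for arbitrary weight distributions, and an exact formula for log-concave ones. Recent solutions of nonconvex spin glasses with more general spins [17, 18] concern Gaussian Hamiltonians, and an empirical risk is not one.

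To my knowledge, even the existence of a limit for BSS was open.

**What is new.** Theorem 3 gives matching bounds for every smooth convex loss and every separable penalty, with a planted signal and no assumption on replica symmetry. Theorem 1 is the resulting formula for BSS. Theorem 2 answers the linear-sparsity question of [1] for i.i.d. Gaussian design and a fixed signal law. Corollary 4 covers generalized linear models.

The proof uses convexity of the loss in place of any property of the weights. It follows the scheme of Guerra [19] and Aizenman–Sims–Starr [20], with a cavity argument over rows as in [21]. It does not use the ultrametricity theorem or the results of [12]–[18].

## 2. Results

Throughout, $n=\lfloor\delta p\rfloor$, and the $n\times p$ matrix $X$ has rows $x_i$ and i.i.d. $N(0,1/p)$ entries. The $\beta_j$ are i.i.d. copies of a variable $B$ with $EB^2<\infty$. The $\omega_i$ are i.i.d., and $X,\beta,\omega$ are independent. "Whp" means with probability tending to one as $p\to\infty$.

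### 2.1 Best subset selection

Let $y=X\beta+\omega$, where $\omega_1$ has all moments and $E\omega_1^2=\sigma^2\ge0$. Put $\pi=P(B\neq0)$. Let $\hat\beta$ be a BSS solution with $s/p\to\alpha$, and set
$$\hat\xi=\frac1p\Big(|\hat\beta-\beta|^2,\ \#\{j:\hat\beta_j\ne0,\beta_j=0\},\ \#\{j:\hat\beta_j\neq0,\beta_j\ne0\}\Big).$$

Let $\mathcal K$ be the set of functions $\kappa:[0,1]\to(0,1]$ for which $1/\kappa$ is continuous, piecewise linear, nonincreasing and concave. Given $r>0$, $\kappa\in\mathcal K$, $\lambda>0$ and $\lambda_0,\lambda_1\in\mathbb R$, let $\Psi$ solve
$$\partial_t\Psi+\tfrac\delta2\big(r\kappa^2\Psi_{zz}-\kappa'\Psi_z^2\big)=0,\qquad \Psi(1,z,B)=\min\Big\{\lambda B^2+zB,\ \lambda_{\mathbf 1\{B\ne0\}}-\frac{z^2}{4\lambda}\Big\}.$$
The ratio $\kappa'/\kappa^2$ is a step function, so $\Psi$ is given by finitely many Gaussian integrals (the Cole–Hopf transform). The value $-\infty$ is allowed. With $G\sim N(0,1)$ independent of $B$, and $\kappa_0=\kappa(0)$, define
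$$\begin{aligned}\Lambda(r,\alpha_0,\alpha_1)=\sup_{\kappa,\lambda,\lambda_0,\lambda_1}\Big\{&\delta\sigma^2\big(\kappa_0-\tfrac{\kappa_0^2}2\big)+\delta r\int_0^1\big(\kappa-\tfrac{\kappa^2}2+\tfrac{t\kappa'}2\big)dt\\&+E\Psi(0,\sigma\sqrt\delta\,\kappa_0G,B)-\lambda r-\lambda_0\alpha_0-\lambda_1\alpha_1\Big\}.\end{aligned}\tag{1}$$
For $r=0$, put $\Lambda=\delta\sigma^2/2$ if $\alpha_1=\pi$ and $0\le\alpha_0\le1-\pi$, and $\Lambda=\infty$ otherwise.

**Theorem 1.** *Let $0<\alpha<\min(1,\delta)$ and $D=\{(r,\alpha_0,\alpha_1)\in[0,\infty)^3:\alpha_0+\alpha_1\le\alpha\}$. Then $\Lambda$ attains its minimum $L_*$ over $D$ on a closed set $\mathcal M$, and in probability*
$$\frac1{2p}|y-X\hat\beta|^2\to L_*,\qquad \operatorname{dist}(\hat\xi,\mathcal M)\to0.$$

If $\mathcal M$ is a single point, the mean squared error tends to $r$, the false discovery proportion to $\alpha_0/(\alpha_0+\alpha_1)$, and the true positive proportion to $\alpha_1/\pi$. I do not prove uniqueness of the minimizer; it would fail at a first-order phase transition. The next result does not need it.

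Let $L_{\rm RS}$ be the infimum over $D$ obtained by allowing only constant $\kappa$ in (1). This is Gordon's bound, that is, the replica-symmetric value.

**Theorem 2.** *Let $\pi<1$, $0<\alpha<\min(\pi,\delta)$ and $\sigma\ge0$.*

*(a) There is $c>0$ such that whp BSS makes at least $cp$ false discoveries.*

*(b) If also $\alpha<1-\pi$, then $L_{\rm RS}<L_*$.*

So BSS, like the Lasso, has a positive false discovery proportion throughout the proportional early path, at every signal strength.

### 2.2 The general formula

Write $\ell_i=\ell(\omega_i,\cdot)$ for the losses and $\ell$ for a generic copy. We assume:

**(A)** $\ell\ge0$ is convex and $C^3$, with $\ell''\le L$ and $|\ell'''|\le L$ for a constant $L$, and $\ell(0)$ has all moments.

This implies $(\ell')^2\le2L\ell$. Let $\rho:\mathbb R\to[0,\infty]$ be any Borel function that is finite at some point $b_0$. Fix $c\in\mathbb R$; the linear model is $c=1$. Set
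$$\mathcal L(b)=\frac1p\sum_{i\le n}\ell_i\big(x_i\cdot(b-c\beta)\big)+\frac1p\sum_{j\le p}\rho(b_j).$$
Let $\varphi:\mathbb R^2\to\mathbb R^d$ be Borel, with first coordinate $(b-cB)^2$ and $|\varphi(b,B)|\le C(1+b^2+B^2)$. Put $\bar\varphi(b)=p^{-1}\sum_j\varphi(b_j,\beta_j)$ and
$$\mathrm{OPT}(\xi,\varepsilon)=\inf\{\mathcal L(b):|\bar\varphi(b)-\xi|\le\varepsilon\}.$$

Fix $\xi\in\mathbb R^d$ with $r:=\xi_1\ge0$. Let $\mathcal U$ be the set of nonnegative, nondecreasing, right-continuous step functions on $[0,r)$. Suppose $\gamma\in\mathcal U$ equals $\gamma_j$ on $[t_{j-1},t_j)$, where $0=t_0<\dots<t_J=r$.

Let $F$ be a function of the endpoint of a centered Gaussian process with independent increments on $[0,r]$. It may also depend on $\omega$ or $B$, which are known at time $0$. Define
$$F_J=F,\qquad F_{j-1}=-\gamma_j^{-1}\log E[e^{-\gamma_jF_j}\mid\mathcal F_{t_{j-1}}],\qquad T_\gamma F=EF_0,$$
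using the conditional expectation when $\gamma_j=0$.

Let $W$ be a Brownian motion and put $\mathcal R(\gamma)=T_\gamma\ell(W_r)$. Equivalently, $\mathcal R(\gamma)=E\Phi(0,0)$, where
$$\partial_t\Phi+\tfrac12(\Phi_{xx}-\gamma\Phi_x^2)=0,\qquad\Phi(r,\cdot)=\ell.$$
Let $dY_t=-\gamma(t)\Phi_x(t,Y_t)\,dt+dW_t$ with $Y_0=0$, and put
$$\Gamma(t)=E\Phi_x(t,Y_t)^2,\qquad h=\delta\Gamma,\qquad K(\gamma)=\delta\mathcal R(\gamma)+\tfrac12\int_0^r\gamma\,d(th(t)).$$
Let $Z$ be a centered Gaussian process, independent of $B$, with independent increments and $EZ_t^2=h(t)$. Define
$$F_\lambda=\inf_{b\in\mathbb R}\{\rho(b)+\lambda\cdot\varphi(b,B)-(b-cB)Z_r\},$$
$$\Lambda(\xi)=\sup_{\gamma\in\mathcal U,\ \lambda\in\mathbb R^d}\{K(\gamma)+T_\gamma F_\lambda-\lambda\cdot\xi\}.\tag{2}$$
Infima of Borel functions are universally measurable and have measurable near-minimizers. We use this without comment.

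**Theorem 3.** *Assume (A).*

*(i) If $v<\Lambda(\xi)$, then for some $\varepsilon>0$, whp $\mathrm{OPT}(\xi,\varepsilon)\ge v$.*

*(ii) If $v>\Lambda(\xi)$, then for every $\varepsilon>0$, whp $\mathrm{OPT}(\xi,\varepsilon)\le v$.*

Together, (i) and (ii) show that $\Lambda$ is lower semicontinuous. Suppose a minimizer $\hat b$ of $\mathcal L$ satisfies $|\hat b|^2\le Cp$ whp, as it does with a ridge term or a box constraint. Covering a compact set by finitely many windows from (i) then gives $\mathcal L(\hat b)\to\min\Lambda$ and $\operatorname{dist}(\bar\varphi(\hat b),\operatorname{argmin}\Lambda)\to0$ in probability.

**Corollary 4 (generalized linear models).** *Let $EB^2>0$ and let $g_i=x_i\cdot\beta\,(pEB^2)^{1/2}/|\beta|$ be the normalized index. Let $y_i$ be a fixed function of $(g_i,\omega_i)$, and use the losses $\ell(y_i,x_i\cdot b)$, where $\ell(y_1,\cdot)$ satisfies (A). Fix any $c$ and take $\varphi_2=(b-cB)B$. Then Theorem 3 holds at every $\xi$ with $\xi_2=0$, with the random loss $\ell(y_1,cg_1+\cdot)$ in (2).*

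Every $b$ has $(b-c\beta)\cdot\beta=0$ for exactly one $c$, so this describes all $b$. It covers $\ell_0$-penalized logistic regression, for example.

## 3. Control representations

Constants $C$ never depend on $\gamma$. We use the standard control formula [22, 23]. If each coordinate of the Gaussian process $Z$ has continuous variance $h(t)$, then
$$T_\gamma F(Z_r)=\inf_vE\Big[F\Big(Z_r-\int\gamma v\,dh\Big)+\tfrac12\int\gamma|v|^2dh\Big].\tag{3}$$
Here $v$ is adapted to any filtration for which $Z$ has independent increments. We need (3) for Lipschitz $F$ and for $F=\ell$.

For $F=\ell$ and $Z=W$, the optimal control is the martingale $M_t=\Phi_x(t,Y_t)$, with $dM=\Phi_{xx}dW$ and $M_r=\ell'(Y_r)$. Hence $\Gamma$ is continuous and nondecreasing, and
$$\mathcal R(\gamma)=E\ell(Y_r)+\tfrac12\int\gamma\Gamma\,dt\le\bar\ell:=E\ell(W_r).\tag{4}$$
By Girsanov's theorem, the transitions of $Y$ have densities $e^{-\gamma_j(F_j-F_{j-1})}$ relative to those of $W$.

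**Lemma 5.** *The quantities $h(r)$, $\int\gamma\,dh$ and $K(\gamma)$ lie in $[0,C]$. For all $\gamma,\tilde\gamma\in\mathcal U$, with $\Gamma$ computed from $\gamma$,*
$$\mathcal R(\tilde\gamma)\ge\mathcal R(\gamma)-\tfrac12\int(\tilde\gamma-\gamma)\Gamma\,dt.\tag{5}$$

*Proof.* By (4), $\Gamma(r)\le2L\bar\ell$ and $\int\gamma\Gamma\,dt\le2\bar\ell$. The cost in (3) is jointly convex in the starting point and the control, and $L$-semiconcave in the starting point. So $0\le\Phi_{xx}\le L$. By Itô's formula, $\Phi_{xx}(t,Y_t)$ has drift $\gamma\Phi_{xx}^2$. Therefore $\int\gamma\,d\Gamma=E\int\gamma\Phi_{xx}^2dt\le L$. This gives the bounds.

For any control $v$, convexity gives
$$\ell\Big(W_r-\int\tilde\gamma v\,dt\Big)\ge\ell(Y_r)+M_r\int(\gamma M-\tilde\gamma v)\,dt.$$
Add $\frac12\int\tilde\gamma v^2dt$, take expectations, and use $v^2/2-vM\ge-M^2/2$. The cost of $v$ is then at least $E\ell(Y_r)+\int\gamma\Gamma-\frac12\int\tilde\gamma\Gamma$. With (4), this is (5). ∎

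Let $S_N=\{w\in\mathbb R^N:|w|^2=Nr\}$, and give $Z$ $N$ independent coordinates. The filtration includes independent uniform variables at time $0$. For an $\mathcal F_r$-measurable vector $w$, put $m_t=E[w\mid\mathcal F_t]$ and
$$\mathcal J_\gamma(w)=-E\,w\cdot Z_r-\tfrac12\int\gamma\,E|m_t|^2\,dh.$$
By Lemma 5, with $\|w\|^2=E|w|^2$,
$$|\mathcal J_\gamma(w)-\mathcal J_\gamma(w')|\le C(\sqrt N+\|w\|+\|w'\|)\|w-w'\|.\tag{6}$$
For a finite nonempty $A\subset S_N$ and $V:A\to\mathbb R$, define
$$\mathcal P_\gamma(A,V)=K(\gamma)+N^{-1}T_\gamma\min_{w\in A}\{V(w)-w\cdot Z_r\}.$$
In (3), write the minimum as an infimum over random $w$. For fixed $w$ the best control is $v=-m$. This gives a martingale form in the spirit of [24]:
$$\mathcal P_\gamma(A,V)=K(\gamma)+N^{-1}\inf_{w\in A\text{ random}}\{EV(w)+\mathcal J_\gamma(w)\}.\tag{7}$$
In the same way,
$$T_\gamma F_\lambda=\inf_{b\in L^2}\{E\rho(b)+\lambda\cdot E\varphi(b,B)+\mathcal J_\gamma(b-cB)\}.\tag{8}$$
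To justify (8), first impose $|b|,\rho(b)\le k$, which makes $F_\lambda$ Lipschitz. Then let $k\to\infty$, using monotone convergence on the left and dominated convergence on the right. Identity (8) also holds for each fixed value of $B$, and in enlarged filtrations.

The infimum of $E\rho(b)+\mathcal J_\gamma(b-cB)$ subject to $E\varphi=\xi'$ is convex in $\xi'$, because two choices of $b$ can be mixed by a coin tossed at time $0$. It is bounded below by $-C(1+\xi'_1)$. So the Fenchel–Moreau theorem and (8) give
$$\Lambda(\xi)=\sup_\gamma\Big\{K(\gamma)+\lim_{\varepsilon\downarrow0}\ \inf_{|E\varphi(b,B)-\xi|\le\varepsilon}\big[E\rho(b)+\mathcal J_\gamma(b-cB)\big]\Big\}.\tag{9}$$

**Lemma 6.** *For each $\varepsilon>0$ there is a finite $\mathcal U_\varepsilon\subset\mathcal U$ such that, for all $N,A,V$,*
$$\sup_{\mathcal U}\mathcal P_\gamma(A,V)\le\max_{\mathcal U_\varepsilon}\mathcal P_\gamma(A,V)+\varepsilon.$$

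*Proof.* Put $H=h(r)$ and write $Z_t=\sqrt H\,\mathsf W_{h(t)/H}$, with $\mathsf W$ a Brownian motion on $[0,1]$. Then
$$\mathcal J_\gamma(w)=-\sqrt H\,E\,w\cdot\mathsf W_1-\tfrac12\int_0^1\nu(u)e_w(u)\,du,\qquad e_w(u)=E\big|E[w\mid\mathcal F^{\mathsf W}_u]\big|^2.$$
Here $\nu$ is nondecreasing and $\int\nu=\int\gamma\,dh\le C$. If $H=0$, take $\nu=0$.

Replace $w$ by the same function of the Brownian motion $(1-\eta)^{-1/2}\mathsf W_{(1-\eta)u}$. This preserves the law of $w$, multiplies the first term by $\sqrt{1-\eta}$, and increases $e_w$. It also makes $e_w=Nr$ on $[1-\eta,1]$. So restricting (7) to such $w$ changes $\mathcal P_\gamma$ by at most $C\eta$.

Uniformly in $N,A,V$, the restricted value is Lipschitz in $K$, $\sqrt H$, $\int\nu$ and $\nu|_{[0,1-\eta]}\in L^1$. These parameters range over a precompact set, since $\nu$ is monotone and at most $C/\eta$ on $[0,1-\eta]$. ∎

We record two more estimates. Since $\|X\|\le C$ whp, whp for all $w,w'$,
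$$\Big|\sum_i\ell_i(x_i\cdot w)-\sum_i\ell_i(x_i\cdot w')\Big|\le C(\sqrt p+|w|+|w'|)|w-w'|.\tag{10}$$
For finite $A\subset S_p$, let
$$\mathcal E(A,V)=p^{-1}\min_{w\in A}\Big\{\sum_{i\le n}\ell_i(x_i\cdot w)+V(w)\Big\}.$$
Adding a row raises the minimum by at most the new loss at the old minimizer. By the Efron–Stein inequality,
$$\operatorname{Var}\mathcal E(A,V)\le C/p.\tag{11}$$

## 4. Synchronization

### 4.1 Cascades

Fix $0=\zeta_0<\dots<\zeta_{k+1}=1$ with $k\ge1$. Put $d_l=\zeta_{l+1}-\zeta_l$ and $\mu=\max_l d_l$. Let $(v_\tau)_{\tau\in\mathbb N^k}$ be the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_k$. Each vertex $\tau|l$, including the root, carries an independent mark whose law depends only on $l$.

Let $F(\tau)$ be a function of the marks on the path to $\tau$, with $e^F$ integrable given the root. Put $F_k=F$ and $F_{l-1}=\zeta_l^{-1}\log E_le^{\zeta_lF_l}$, where $E_l$ integrates the mark at level $l$. Let $\langle\cdot\rangle$ average over independent *replicas* drawn with weights proportional to $v_\tau e^{F(\tau)}$. Let $a_{ij}\in\{0,\dots,k\}$ be the depth of the last common ancestor of replicas $i$ and $j$. We use three standard facts [25, Chapters 2 and 4].

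**(C1)** $E\log\sum_\tau v_\tau e^{F(\tau)}=EF_0$. Given the root, this logarithm minus $F_0$ is a difference of two copies of the logarithm of the unnormalized total mass of the cascade. Its conditional variance is therefore bounded in terms of $\zeta$ alone.

**(C2)** Under $E\langle\cdot\rangle$, the law of the ultrametric array $(a_{ij})$ does not depend on $F$, and
$$P(a_{12}=l)=d_l,\qquad P(a_{12}=j,\,a_{13}=l)=\tfrac12d_jd_l+\tfrac12d_l\mathbf 1_{j=l}.$$

**(C3)** Given this array, the root mark has its original law. The other marks on the sampled paths are generated down the tree with densities $e^{\zeta_l(F_l-F_{l-1})}$, independently after paths split.

### 4.2 The overlap is nearly a function of the depth

Fix $\theta>0$. A *system* is the Gibbs measure on $A\times\mathbb N^k$, with $A\subset S_p$ finite, that has weights
$$v_\tau\exp\Big(-\theta V(w)-\theta\sum_{i\le m}\ell_i(x_i\cdot w)+\sum_{l=0}^k\sqrt{y_l}\,z_{\tau|l}\cdot w\Big).\tag{12}$$
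The $z$'s are independent standard Gaussian vectors, $m\le2\delta p$, and the rows have i.i.d. centered Gaussian entries of variance at most $1/p$. The rows and losses count as part of the root mark.

Let $\mathcal Z$ be the sum of the weights. The *free energy* is $-\theta^{-1}E\log\mathcal Z$. Put
$$R_{12}=\frac{w^1\cdot w^2}p,\qquad q_l=d_l^{-1}E\langle R_{12}\mathbf 1_{a_{12}=l}\rangle,\qquad\Delta=E\langle(R_{12}-q_{a_{12}})^2\rangle.$$

**Lemma 7.** *We have $0\le q_0\le\dots\le q_k\le r$. Let $y=y^0+u$, where $y^0\ge0$ lies in a bounded set and $u$ is uniform on $[\eta,2\eta]^{k+1}$. For fixed $\theta,\zeta,\eta$,*
$$E_u\Delta\le3r^2\sqrt\mu+o(1)$$
*as $p\to\infty$, uniformly over systems.*

Mourrat [26] proved such an estimate from the ultrametricity theorem and further perturbations. Engler and Ko [27] showed, for multi-species spin glasses, that a cascade field alone forces synchronization. The proof below uses only three replicas.

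*Proof.* **Step 1: concentration.** Adding row $i$ lowers $\log\mathcal Z$ by an amount between $0$ and $\theta\langle\ell_i(x_i\cdot w)\rangle$, where the average omits that row. Apply Efron–Stein to the rows, the root vector $z_{\tau|0}$ and the rest of the cascade. With the Gaussian Poincaré inequality and (C1), this gives $\operatorname{Var}\log\mathcal Z\le Cp$.

The function $\phi=p^{-1}\log\mathcal Z$ is convex in $s_l=\sqrt{y_l}$, and $\phi'=\langle U_l\rangle$ with $U_l=z_{\tau|l}\cdot w/p$. Gaussian integration by parts gives $E\phi'=s_l(r-E\langle R_{12}\mathbf 1_{a_{12}\ge l}\rangle)$, which is bounded. Moreover, $E\langle(U_l-\langle U_l\rangle)^2\rangle=E\phi''/p$, and convexity gives
$$E|\phi'-E\phi'|\le E\phi'(s_l+\epsilon)-E\phi'(s_l-\epsilon)+Cp^{-1/2}/\epsilon.$$
Integrate both relations in $s_l$ and take $\epsilon=p^{-1/4}$. We get $E\langle|U_l-E\langle U_l\rangle|\rangle=o(1)$. Here and in the rest of this proof, $o(1)$ is meant in $L^1$ with respect to $u$.

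Let $f$ be a bounded nonrandom function of two replicas. Integrating $E\langle fU_l\rangle$ by parts gives the Ghirlanda–Guerra identity
$$E\langle fQ_{13}\rangle=\tfrac12E\langle f\rangle E\langle Q_{12}\rangle+\tfrac12E\langle fQ_{12}\rangle+o(1)\tag{13}$$
for $Q_{ij}=R_{ij}\mathbf 1_{a_{ij}\ge l}$. Taking differences, it also holds for $Q_{ij}=R_{ij}\mathbf 1_{a_{ij}=l}$. We use it in this second form.

**Step 2: different levels.** Generate the marks along one path as in (C3), and then $w$. Let $m_l$ be the conditional mean of $w$ given the marks up to level $l$, and put $D_l=w\cdot m_l/p$. By (C3), $q_l=E|m_l|^2/p=ED_l$. Since $(m_l)$ is a martingale, the $q_l$ are ordered.

For $j\ne l$, take $f=R_{12}\mathbf 1_{a_{12}=j}$ in (13). By (C2) and (C3), the left side is $\frac12d_jd_lE[D_jD_l]$. The right side is $\frac12d_jd_lq_jq_l+o(1)$. So the $D_l$ are asymptotically uncorrelated, and
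$$\operatorname{Var}D_l+\operatorname{Var}D_{l-1}\le E(D_l-D_{l-1})^2+o(1)\le r(q_l-q_{l-1})+o(1).$$
Summing over $l$ gives $\sum_l\operatorname{Var}D_l\le r^2+o(1)$.

**Step 3: equal levels.** Let $A_l=d_l^{-1}E\langle R_{12}^2\mathbf 1_{a_{12}=l}\rangle$. By (C2), the event $a_{12}=a_{13}=l$ has probability $\frac12d_l(1+d_l)$. Its part where also $a_{23}=l$ has probability
$$\tfrac12d_l(1+d_l)-\tfrac12d_l(1-\zeta_{l+1})\ge\tfrac12d_l\zeta_{l+1}.$$
By (C3), $R_{12}R_{13}$ has conditional mean $ED_l^2$ on that part. On each of the two parts its conditional mean is at most $A_l$, by Cauchy–Schwarz. So (13) with $f=R_{12}\mathbf 1_{a_{12}=l}$ gives
$$\tfrac12d_lA_l\le\tfrac12d_l(1+d_l)A_l-\tfrac12d_l\zeta_{l+1}(A_l-ED_l^2)+o(1).$$
Hence $A_l-ED_l^2\le r^2d_l/\zeta_{l+1}+o(1)$, and
$$\Delta=\sum_ld_l(A_l-q_l^2)\le r^2\sum_l\frac{d_l^2}{\zeta_{l+1}}+r^2\mu+o(1).$$
Splitting the last sum according to whether $\zeta_{l+1}\le\sqrt\mu$ bounds it by $2\sqrt\mu$. ∎

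### 4.3 Ideal fields

Given $q$, put $\gamma_q(t)=\theta\sum_ld_l\mathbf 1_{q_l\le t}$. Let $g\ge0$ be nondecreasing on $[0,r]$. An *ideal $g$-field* is defined on a fresh cascade. It is the sum of Gaussian marks of variances $g(q_0),\,g(q_1)-g(q_0),\dots$ along the path, plus a Gaussian of variance $g(r)-g(q_k)$ sampled separately with each replica. It has variance $g(r)$ and covariance $g(q_{a_{12}})$ between distinct replicas.

Write $\langle\cdot\rangle'$ for the replica average in this model. By (C1), for a function $F$ of the field,
$$-\theta^{-1}E\log\langle e^{-\theta F}\rangle'=T_{\gamma_q}F,\tag{14}$$
where the process on the right has variance $g(t)$. This quantity is additive over functions of independent fields.

**Lemma 8.** *Consider sequences of random averages $\langle\cdot\rangle,\langle\cdot\rangle'$ and vector-valued functions $f,f'$ of two replicas, with $\langle|f|^2\rangle$ and $\langle|f'|^2\rangle'$ tight. Suppose that, for every $N$, the values of $f$ and of $f'$ at $N$ disjoint pairs of replicas can be coupled so that their difference tends to $0$ in probability. Then the Lévy–Prokhorov distance between the laws of $\langle f\rangle$ and $\langle f'\rangle'$ tends to $0$.*

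*Proof.* The mean over the $N$ pairs approximates $\langle f\rangle$ with conditional variance at most $\langle|f|^2\rangle/N$. The same holds for $f'$. Let $N\to\infty$ last. ∎

We apply this first to the addition of one row. Take any sequence of systems with $\Delta\to0$, where $\theta$ is fixed but the cascades may vary. Let $x\sim N(0,I/p)$ be a fresh row.

Given finitely many replicas, the variables $x\cdot w^i$ are Gaussian with covariances $R_{ij}$. By (C2) and continuity of the matrix square root, they can be coupled with an ideal field with $g(t)=t$, up to a vanishing error. Also $0\le-\log\langle e^{-\theta\ell}\rangle\le\theta\langle\ell\rangle$, which is bounded in $L^2$. So Lemma 8 and (14) give
$$-\theta^{-1}E\log\langle e^{-\theta\ell(x\cdot w)}\rangle-\mathcal R(\gamma_q)\to0.\tag{15}$$

Call an error *negligible* if it is uniformly bounded and tends to $0$ along every sequence with $p\to\infty$ and $\Delta\to0$. By Lemma 7, its average over $u$ vanishes, uniformly over systems, when $p\to\infty$, then $\eta\to0$, then $\mu\to0$.

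## 5. Two matching bounds

Both propositions are trivial for $r=0$, so let $r>0$. The first is close to [16, Theorem 2.1], which treats bounded Lipschitz losses at positive temperature by a similar Poisson interpolation.

**Proposition 9.** *Fix $\gamma\in\mathcal U$ and $C_0$. Uniformly over $A\subset S_p$ with $|A|\le e^{C_0p}$ and over $V$,*
$$E\mathcal E(A,V)\ge\mathcal P_\gamma(A,V)-o(1).$$

*Proof.* Take $\theta>\max\gamma$ and a grid $\zeta$ containing the values of $\gamma/\theta$. Then $\gamma=\gamma_{q^*}$ for some $q^*$ with $q_k^*=r$. Write $\Gamma_l=\Gamma(q_l^*)$. Since $\Gamma$ is nondecreasing, (5) gives, for every ordered $q$,
$$\mathcal R(\gamma_q)\ge\mathcal R(\gamma)-\frac\theta2\sum_ld_l\int_{q_l}^{q^*_l}\Gamma\,dt\ge\mathcal R(\gamma)-\frac\theta2\sum_ld_l\Gamma_l(q_l^*-q_l).\tag{16}$$

For $0\le t\le\delta p$, consider (12) with a Poisson$(t)$ number $m$ of rows distributed as $x_1$, and with $y=y^0+u$, where
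$$y_0^0+\dots+y_l^0=\theta^2(\delta-t/p)\Gamma_l.$$
Let $\mathcal G(t)$ be the free energy, averaged over $m$ and $u$. The event $m>2\delta p$ has exponentially small probability.

Differentiating the Poisson weights adds one row. So (15) and Gaussian integration by parts give, up to the average of a negligible error,
$$\mathcal G'(t)=E_{m,u}\Big[\mathcal R(\gamma_q)+\frac\theta2\Big(r\Gamma(r)-\sum_ld_l\Gamma_lq_l\Big)\Big].$$
By (16), the bracket is at least
$$\mathcal R(\gamma)+\frac\theta2\Big(r\Gamma(r)-\sum_ld_l\Gamma_lq_l^*\Big)=\mathcal R(\gamma)+\tfrac12\int\gamma\,d(t\Gamma)=K(\gamma)/\delta.$$

It remains to identify the endpoints. By Jensen's inequality, the perturbation $u$ lowers the free energy by between $0$ and $(k+1)\eta rp/\theta$. Replacing $-\theta^{-1}\log\sum_we^{-\theta(\cdot)}$ by a minimum raises it by between $0$ and $C_0p/\theta$. Each row changes it by at most $\bar\ell$. Hence, using (14),
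$$\mathcal G(\delta p)\le pE\mathcal E(A,V)+O(\sqrt p),$$
$$\mathcal G(0)\ge T_\gamma\min_A\{V(w)-w\cdot Z_r\}-p\,\frac{C_0+(k+1)\eta r}\theta.$$
Integrate $\mathcal G'$ and let $p\to\infty$, $\eta\to0$, $\mu\to0$, $\theta\to\infty$, in this order. ∎

**Proposition 10.** *Fix $N$ and $C_0$. Let $A_j\subset S_N$ and $V_j:A_j\to[0,C_0]$, with $1\le|A_j|\le C_0$. For $p=JN$, uniformly as $J\to\infty$,*
$$E\mathcal E\Big(\prod_{j\le J}A_j,\sum_{j\le J}V_j\Big)\le\frac1J\sum_{j\le J}\sup_\gamma\mathcal P_\gamma(A_j,V_j)+\frac{\bar\ell}N+o(1).$$

*Proof.* Let $\mathcal G_j$ be the free energy of (12) on the first $j$ blocks, with $y=u$ and with $\lfloor\delta jN\rfloor$ rows of entry variance $1/(jN)$. We bound $\mathcal G_{j+1}-\mathcal G_j$. Write $p=jN$, $p'=p+N$, $n=\lfloor\delta p\rfloor$ and $n'=\lfloor\delta p'\rfloor$. Constants may now depend on $\theta,N,C_0$, but not on the cascade.

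**Step 1: a common base.** Let $g_i,\tilde g_i\in\mathbb R^p$ and $\bar g_i\in\mathbb R^N$ be independent standard Gaussian vectors, and put $S_i=g_i\cdot w/\sqrt{p'}$. Let $\langle\cdot\rangle$ be the system on $j$ blocks with losses $\ell_i(S_i)$, $i\le n$. Define
$$f_1=\sum_{e\in A_{j+1}}\exp\Big(-\theta V_{j+1}(e)-\theta\sum_{i\le n'}\ell_i\Big(S_i+\frac{\bar g_i\cdot e}{\sqrt{p'}}\Big)+\theta\sum_{i\le n}\ell_i(S_i)\Big),$$
$$f_2=\exp\Big(-\theta\sum_{i\le n}\Big[\ell_i\Big(S_i+\sqrt{\tfrac N{pp'}}\,\tilde g_i\cdot w\Big)-\ell_i(S_i)\Big]\Big).$$
We have $1/p'+N/(pp')=1/p$. By Jensen's inequality, dropping the cascade field on the new block raises the free energy. Therefore
$$\mathcal G_{j+1}-\mathcal G_j\le-\theta^{-1}E\log\langle f_1\rangle+\theta^{-1}E\log\langle f_2\rangle.\tag{17}$$

Let $\langle\cdot\rangle_-$ be the base system without rows 1 and 2, and define $q$ and $\Delta$ from it. Put $\gamma=\gamma_q$, with its $Y,\Gamma,h$. Consider any sequence with $p\to\infty$ and $\Delta\to0$. The density of $\langle\cdot\rangle$ relative to $\langle\cdot\rangle_-$ is at most $\exp(\theta\langle\ell_1+\ell_2\rangle_-)$, which is tight. So $R_{12}-q_{a_{12}}\to0$ in probability under $E\langle\cdot\rangle$ as well.

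**Step 2: averages over rows.** Let $\chi=E\ell''(Y_r)$, and let $\psi_i$ be any one of
$$\ell_i'(S_i^1)\ell_i'(S_i^2)-\Gamma(q_{a_{12}}),\qquad\ell_i'(S_i^1)^2-\Gamma(r),\qquad\ell_i''(S_i^1)-\chi.$$
Superscripts denote replicas. We claim that
$$E\Big\langle\Big(\frac1n\sum_{i\le n}\psi_i\Big)^2\Big\rangle\to0.\tag{18}$$
Reweighting by $e^{-\theta\ell_i(S_i)}$ lowers the mean of every increasing function of $\ell_i(S_i)$. So all moments of $\ell_i(S_i)$ and $\psi_i$ are bounded under $E\langle\cdot\rangle$. By symmetry of the rows, the left side of (18) is $E\langle\psi_1\psi_2\rangle+O(1/n)$. With $\Theta=e^{-\theta\ell_1(S_1)-\theta\ell_2(S_2)}$,
$$\langle\psi_1\psi_2\rangle=\langle\psi_1\psi_2\Theta^1\Theta^2\rangle_-\big/\langle\Theta\rangle_-^2.$$
The integrands are bounded, the denominator is bounded away from zero in probability, and the ratio is bounded in $L^2$. The same is true when $S_1,S_2$ are independent ideal fields with $g(t)=t$. So by Lemma 8 we may compute the expectation in the ideal model.

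There, by (C3), the two rows are independent given $a_{12}=l$. In each row, $S^1$ and $S^2$ are the endpoints of two copies of $Y$ that agree until time $q_l$ and are conditionally independent afterwards. Since $M$ is a martingale ending at $\ell'(Y_r)$, each $\psi_i$ has conditional mean zero. This proves (18).

**Step 3: the cavity fields.** Condition on the base system and on finitely many replicas. In $f_1$ and $f_2$, the shift of each $S_i$ is a centered Gaussian of variance $Nr/p'$, independent over $i$. Expand the losses with $i\le n$.

* The third-order terms sum to $O_P(p^{-1/2})$.
* By (18) and the law of large numbers, the second-order terms sum to $\delta\chi Nr/2+o_P(1)$, in both $f_1$ and $f_2$.
* In $f_1$, the first-order term is $-e\cdot\hat Z$, where $\hat Z\in\mathbb R^N$ is Gaussian with independent coordinates. Their covariance between replicas is $p'^{-1}\sum_i\ell'_i(S_i^1)\ell'_i(S_i^2)$. By (18), they can be coupled with ideal $h$-fields.
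* In $f_2$, the first-order term is Gaussian with that covariance multiplied by $NR_{12}$. It can be coupled with an ideal field with $g(t)=Nth(t)$.

The arguments of the $n'-n$ new losses can be coupled with further independent ideal fields with $g(t)=t$. Their dependence on $e$ is $O_P(p^{-1/2})$.

We check integrability. The variable $\Xi=\max_wp^{-1}\sum_{i\le n}\ell_i'(S_i)^2$ has bounded moments, by the operator norm bound for Gaussian matrices. By convexity of the losses, the second moments of $f_1$ and $f_2$ given the base are at most $Ce^{C\Xi}$. This gives the tightness in Lemma 8. With the concavity of $\log^2(\mathrm e+x)$, it also bounds $\log_+\langle f_1\rangle$ and $\log_+\langle f_2\rangle$ in $L^2$. The negative parts are bounded in $L^2$ by $\log\langle f\rangle\ge\langle\log f\rangle$ and $\ell''\le L$. The same bounds hold in the ideal model.

Now apply Lemma 8 and (14) to (17). The second-order terms cancel, and the field in $f_2$ contributes $\frac N2\int\gamma\,d(th)$. Bound the sum over $e$ from below by its largest term. Up to a negligible error,
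$$\begin{aligned}\mathcal G_{j+1}-\mathcal G_j&\le T_\gamma\min_{e}\{V_{j+1}(e)-e\cdot Z_r\}+(n'-n)\mathcal R(\gamma)+\frac N2\int\gamma\,d(th)\\&\le N\mathcal P_\gamma(A_{j+1},V_{j+1})+\bar\ell.\end{aligned}$$

**Step 4: summation.** Average over $u$ and sum over $j<J$. As in Proposition 9,
$$JN\,E\mathcal E\le\mathcal G_J+\theta^{-1}J\big(\log C_0+(k+1)\eta rN\big).$$
Let $J\to\infty$, $\eta\to0$, $\mu\to0$, $\theta\to\infty$, in this order. ∎

## 6. Proofs of Theorem 3 and Corollary 4

Here $\varepsilon\in(0,1)$, and $C$ depends on neither $\varepsilon$ nor $N$.

**Rounding.** Fix a $\sqrt{\varepsilon N}$-net of $S_N$ with at most $e^{C_\varepsilon N}$ points. Given $\beta\in\mathbb R^N$, let $\mathcal B\subset\mathbb R^N$ be a nonempty set of vectors with finite penalty and $|\bar\varphi(b)-\xi|\le\varepsilon$. Round each $b-c\beta$ to a nearest net point. It moves by at most $2\sqrt{\varepsilon N}$.

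Let $A$ be the set of points obtained. For each $w\in A$, choose a preimage $b(w)$ whose total penalty, denoted $V(w)$, is within $1$ of the infimum over all preimages.

**Proof of (i).** Choose $\gamma,\lambda$ for which the expression in (2) exceeds $v$. Condition on $\beta$. Take $N=p$, and let $\mathcal B$ consist of all vectors with finite penalty in the window. If there are none, then $\mathrm{OPT}=\infty$. Otherwise (10), (11) and Proposition 9 give, whp,
$$\mathrm{OPT}(\xi,\varepsilon)\ge\mathcal P_\gamma(A,V)-C\sqrt\varepsilon.$$
In (7), replace $w$ by $b(w)-c\beta$. By (6), this costs at most $C\sqrt\varepsilon$. Add $\lambda\cdot(\bar\varphi(b(w))-\xi)$, which costs at most $|\lambda|\varepsilon$. The expression is now a sum over coordinates. Applying (8) to each coordinate gives
$$\mathcal P_\gamma(A,V)\ge K(\gamma)+\frac1p\sum_j(T_\gamma F_\lambda)\big|_{B=\beta_j}-\lambda\cdot\xi-C\sqrt\varepsilon-|\lambda|\varepsilon.$$
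The summands are at most $C(1+\beta_j^2)$ and have mean $T_\gamma F_\lambda>-\infty$. Apply the law of large numbers and take $\varepsilon$ small. ∎

**Proof of (ii).** By (9), for each $\gamma\in\mathcal U_\varepsilon$ there is a random variable $b^\gamma$ with
$$|E\varphi(b^\gamma,B)-\xi|\le\varepsilon/2,\qquad K(\gamma)+E\rho(b^\gamma)+\mathcal J_\gamma(b^\gamma-cB)<v.$$
Let $C_1=1+\max_\gamma E\rho(b^\gamma)$. For a block of $N$ signal coordinates, let $\mathcal B$ be the set of vectors in the $\varepsilon$-window with total penalty at most $C_1N$. We claim that, on an event of probability tending to one as $N\to\infty$,
$$\mathcal B\ne\emptyset\quad\text{and}\quad\sup_\gamma\mathcal P_\gamma(A,V)\le v+C\sqrt\varepsilon.\tag{19}$$

By Lemma 6, it suffices to treat each $\gamma\in\mathcal U_\varepsilon$ separately. Take $N$ independent copies of $b^\gamma$, each with its own signal and filtration. By the law of large numbers, the resulting vector lies in $\mathcal B$ with probability tending to one. When it does not, and $\mathcal B\neq\emptyset$, replace it by an element of $\mathcal B$.

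By uniform integrability, this changes the vector by $o(\sqrt N)$ in $L^2$. It raises the expected penalty by $o(N)$. By Markov's inequality, both statements also hold conditionally on the signal block, with probability tending to one. Round the vector and use it in (7). Then (6) and the law of large numbers over the $N$ signals give (19).

Now split the $p$ coordinates into blocks of a large fixed size $N$. Call a block *bad* if the above event fails. On a bad block, let $A$ be any single point of $S_N$, with $b(w)=(b_0,\dots,b_0)$ and $V=N\rho(b_0)$. Then $\mathcal P_\gamma(A,V)\le C$. Use $b_0$ also on the fewer than $N$ leftover coordinates. By (10), these coordinates and the resulting change of normalization have a vanishing effect.

By uniform integrability, for large $N$ the sum of $1+\beta_j^2$ over the bad blocks is whp an arbitrarily small multiple of $p$. Condition on $\beta$ and apply Proposition 10 and (11). Whp some point $w$ of the product set has normalized objective at most $v+C\sqrt\varepsilon$.

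The concatenation $b$ of its preimages satisfies $|b-c\beta-w|^2\le5\varepsilon p$ and $|\bar\varphi(b)-\xi|\le2\varepsilon$. By (10), whp $\mathrm{OPT}(\xi,2\varepsilon)\le v+C\sqrt\varepsilon$. Since $v>\Lambda(\xi)$ and $\varepsilon$ are arbitrary, and $\mathrm{OPT}$ is monotone in the window, (ii) follows. ∎

**Proof of Corollary 4.** Let $e=\beta/|\beta|$ and $\tilde X=X(I-ee^\top)+\tilde ge^\top$, with an independent $\tilde g\sim N(0,I/p)$. Then $\tilde X$ has the law of $X$, and $\tilde X$, $\beta$ and $(g_i,y_i)_{i\le n}$ are independent. For $w=b-c\beta$ with $b$ in the window, whp
$$|Xb-cg-\tilde Xw|\le|c|\,|X\beta-g|+|Xe-\tilde g|\,|e\cdot w|\le(C\varepsilon+o(1))\sqrt p.$$
As in (10), the two objectives differ by at most $C\varepsilon+o(1)$. Apply Theorem 3 to $\tilde X$. ∎

## 7. Best subset selection

### 7.1 Proof of Theorem 1

Take $\ell(x)=(x-\omega)^2/2$, $c=1$, $\rho=0$ and
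$$\varphi=\big((b-B)^2,\ \mathbf 1_{b\ne0,B=0},\ \mathbf 1_{b\ne0,B\ne0}\big).$$

**The formula.** The case $r=0$ follows directly from (9). For $r>0$, put $\kappa(t)=(1+\int_t^r\gamma)^{-1}$. Then
$$\Phi(t,x)=\tfrac12\kappa(t)(x-\omega)^2+\tfrac12\int_t^r\kappa,\qquad\Gamma(t)=\sigma^2\kappa_0^2+\int_0^t\kappa^2,\qquad\gamma\,dh=\delta\,d\kappa.$$
By (4), $\frac12\int\gamma\Gamma=\mathcal R(\gamma)-\Gamma(r)/2$. Hence
$$K(\gamma)=\delta\sigma^2\big(\kappa_0-\tfrac{\kappa_0^2}2\big)+\delta\int_0^r\big(\kappa-\tfrac{\kappa^2}2\big)dt+\frac\delta2\int_0^rt\,d\kappa.$$
The function $F_\lambda$ equals $-\infty$ unless the multiplier of $(b-B)^2$ is positive. In that case it is the terminal value of $\Psi$. After rescaling time to $[0,1]$, (2) becomes (1) with the extra condition $\kappa(1)=1$.

We also need the form (9). Put $w=b-B$, let $G$ be known at time $0$, and set
$$Z=\sqrt\delta\Big(\sigma\kappa_0G+\sqrt r\int_0^1\kappa\,dW\Big),$$
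$$I(\kappa,b)=\delta\sigma^2\big(\kappa_0-\tfrac{\kappa_0^2}2\big)+\delta r\int_0^1\big(\kappa-\tfrac{\kappa^2}2\big)dt-E[wZ]+\frac\delta2\int_0^1(rt-Em_t^2)\,d\kappa.\tag{20}$$
Call a sequence of variables $b$ *feasible for $\xi$* if $E\varphi(b,B)\to\xi$. Let $I_*(\kappa,\xi)$ be the smallest lower limit of $I(\kappa,b)$ along feasible sequences. By the duality leading to (9), this is the supremum in (1) over the multipliers, for fixed $\kappa$.

To remove the condition $\kappa(1)=1$, replace $1/\kappa$ by $\min\{1/\kappa,\,1+k(1-t)\}$. This changes $\kappa$ only on a final interval of length $O(1/k)$. On that interval, $rt-Em_t^2\ge-O(1/k)-o(1)$ along feasible sequences. So $I_*$ drops by at most $O(k^{-1/2})$, and the two suprema agree. Thus $\Lambda=\sup_{\kappa\in\mathcal K}I_*(\kappa,\cdot)$ is the function in Theorem 3.

**Boundedness.** For a fixed unit vector $v$, $P(|Xv|\le C\varepsilon)\le(C'\varepsilon)^n$. The $s$-sparse unit vectors have an $\varepsilon$-net of size at most $2^p(3/\varepsilon)^s$. Since $\alpha<\delta$ and $\|X\|\le C$ whp, a union bound with small $\varepsilon$ gives, whp, $|Xb|\ge c_1|b|$ for all $s$-sparse $b$. As $|X\hat\beta|\le|y|$, the vector $\hat\xi$ lies whp in a fixed compact set.

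**Conclusion.** Let $\xi\in D$. A vector in the $\varepsilon$-window of $\xi$ has at most $(\alpha+2\varepsilon)p$ nonzero entries. Keeping only the $s$ largest moves it by at most $|b|\sqrt{3\varepsilon/\alpha}$. So Theorem 3(ii) and (10) bound the BSS objective asymptotically by $\inf_D\Lambda$.

Conversely, cover any compact subset of $D$ by finitely many windows from Theorem 3(i). The objective near that subset is asymptotically at least the minimum of $\Lambda$ on it. Together with boundedness and lower semicontinuity, this gives both limits. ∎

### 7.2 Proof of Theorem 2(a)

First, $L_*>0$. Since $\alpha<\pi$, whp $|\beta_{S^c}|^2\ge c_2p$ for every set $S$ of size $s$. Given such a $\beta$, the residual sum of squares of $S$ stochastically dominates $c_2\chi^2_{n-s}$. Now use $P(\chi^2_{n-s}\le\varepsilon n)\le(C\varepsilon)^{(n-s)/2}$ and a union bound over $S$. The inequality $\alpha<\pi$ also forces $r>0$ on $\mathcal M$.

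By Theorem 1 and boundedness of $\hat\xi$, it suffices to show that $\alpha_0>0$ on $\mathcal M$. Suppose that $\xi=(r,0,\alpha_1)\in\mathcal M$. For small $\eta>0$, put $\eta'=(1-\pi)\eta$ and
$$\xi_\eta=(1-\eta/\alpha)(r+\eta',\eta',\alpha_1)+(\eta/\alpha)(EB^2,0,0)\in D.$$
We show that $\Lambda(\xi_\eta)<L_*$, a contradiction. Fix $\kappa$ and let $H=EZ^2$. We use two bounds.

For the first, take a sequence $b$ feasible for $\xi$ with $\limsup I(\kappa,b)\le L_*$. Let $z_\eta$ be the upper $\eta$-quantile of $N(0,1)$. Change $b$ to $1$ on the event
$$\Omega=\{B=0,\ b=0,\ Z>\sqrt Hz_\eta\},$$
whose probability tends to $\eta'$. This raises $E[wZ]$ by at least $\eta'z_\eta\sqrt H-o(1)$. Since $B$ is known at time $0$, it lowers $Em_t^2$ by at most $2E[|b|;B=0]=o(1)$.

Next, toss an independent coin at time $0$, and with probability $\eta/\alpha$ replace $b$ by $0$. The new sequence is feasible for $\xi_\eta$. This step, and the change of the parameter $r$ in (20), cost at most $C\eta$. Hence
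$$I_*(\kappa,\xi_\eta)\le L_*-\eta'z_\eta\sqrt H+C\eta.$$

For the second bound, realize a sequence feasible for $\xi_\eta$ by functions of $B$ and of the uniform variable at time $0$. Then $E[wZ]=0$ and $m_t=w$. So (20) gives
$$I_*(\kappa,\xi_\eta)\le C\sqrt H.$$

Choose $H_0>0$ with $C\sqrt{H_0}\le L_*/2$. Use the second bound when $H\le H_0$, and the first otherwise. Since $z_\eta\to\infty$, we get $\Lambda(\xi_\eta)\le L_*-\eta$ for small $\eta$. ∎

### 7.3 Proof of Theorem 2(b)

Fix $\xi\in\mathcal M$. Put $Q=\sigma^2+r$ and $\mathsf N=(\sigma G+\sqrt rW_1)/\sqrt Q$. Let $\mathsf w$ be the largest limit of $E[w\mathsf N]$ along sequences feasible for $\xi$. For constant $\kappa$,
$$I_*(\kappa,\xi)=\delta Q(\kappa-\kappa^2/2)-\kappa\sqrt{\delta Q}\,\mathsf w.$$
The supremum over constant $\kappa$ is Gordon's bound $\frac12(\sqrt{\delta Q}-\mathsf w)_+^2$. It suffices to show that this is less than $L_*$.

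**Step 1: near-maximizers have a jump.** Put $S=\{b\ne0\}$ and $u(b)=E[w^2;S]$. Some feasible sequence has $u\to u_0>0$. Otherwise, setting $b=0$ on $\{B=0\}$ would change every feasible sequence by $o(1)$ in $L^2$. Then $(r,0,\alpha_1)$ would lie in $\mathcal M$, contrary to §7.2.

By Cauchy–Schwarz,
$$E[w\mathsf N]\le E[B\mathsf N;S]+\sqrt{u\,E[\mathsf N^2;S]}.\tag{21}$$
Equality is reached, without changing $E\varphi$, by making $w$ a positive multiple of $\mathsf N$ on $S$. Taking $S$ independent of $\mathsf N$ shows that $\mathsf w>0$.

Along sequences attaining $\mathsf w$, the lower limit of $u$ is at least a fixed positive constant. Indeed, suppose $u\to0$ along such a sequence. Mix it, with probability $\eta$, with the sequence having $u\to u_0$. In (21) this gains order $\sqrt\eta$ and loses $O(\eta)$, which is impossible.

So along such sequences Cauchy–Schwarz is asymptotically tight, and $S\cap\{B=0\}$ asymptotically maximizes $E[\mathsf N^2;S,B=0]$. Along a subsequence,
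$$b\,\mathbf 1_{B=0}\to c_3\,\mathsf N\,\mathbf 1_{|\mathsf N|>z,\,B=0}\quad\text{in }L^2.$$
Here $c_3$ is bounded below by a fixed positive constant, and $P(|\mathsf N|>z)=\alpha_0/(1-\pi)\in(0,1)$.

This limit jumps at $\mathsf N=z>0$. With probability of order $\sqrt{1-t}$, the mean $E[\mathsf N\mid\mathcal F_t]$ lies within one conditional standard deviation of $z$. Therefore $e_t(b)=E(w-m_t)^2$ satisfies
$$\liminf e_t(b)\ge c_4\sqrt{1-t}\tag{22}$$
for $t$ near $1$, uniformly over sequences attaining $\mathsf w$.

**Step 2: perturbing $\kappa$.** Suppose Gordon's bound equals $L_*$. Since $L_*>0$ and $\mathsf w>0$, it is attained at a constant $\kappa_0\in(0,1)$. For small $\epsilon,\eta>0$, define $\kappa_\eta\in\mathcal K$ by
$$1/\kappa_\eta=1/\kappa_0-\eta(t-1+\epsilon)_+.$$
Since $I_*(\kappa_\eta,\xi)\le L_*=I_*(\kappa_0,\xi)$, we can choose $b_\eta$ with
$$|E\varphi(b_\eta,B)-\xi|\le\eta,\qquad I(\kappa_\eta,b_\eta)\le L_*+\eta^2,\qquad I(\kappa_0,b_\eta)\ge L_*-\eta^2.$$
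As $\eta\to0$, this sequence attains $\mathsf w$.

We have $\int(t-1+\epsilon)_+dW=\int_{1-\epsilon}^1(W_1-W_t)\,dt$ and $E[w(W_1-W_t)]\le\sqrt{e_t(1-t)}$. So expanding (20) gives
$$\begin{aligned}2\eta^2&\ge I(\kappa_\eta,b_\eta)-I(\kappa_0,b_\eta)\\&\ge\eta\kappa_0^2\int_{1-\epsilon}^1\Big[\frac\delta2\big(e_t-r(1-t)\big)-\sqrt{\delta re_t(1-t)}\Big]dt-O(\eta^2)\\&\ge\eta\kappa_0^2\int_{1-\epsilon}^1\Big[\frac\delta4e_t-\Big(1+\frac\delta2\Big)r(1-t)\Big]dt-O(\eta^2).\end{aligned}$$
By (22) and Fatou's lemma, for a small fixed $\epsilon$ the last integral has a positive lower limit as $\eta\to0$. This is a contradiction. ∎
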